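# The mean-field limit of the Cucker–Smale model with strongly singular communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the pressureless Euler-alignment system from the Cucker–Smale particle system with communication weight $|x|^{-\alpha}$, without cut-off, in every dimension $d$ and for every $1\le\alpha<d+2$. This covers the whole range of the fractional Euler-alignment system. The convergence is quantitative and holds as long as the limiting solution is classical. Vacuum and singular forces of either sign are allowed. For flocking solutions on the torus the convergence is uniform in time. The same estimate gives weak–strong uniqueness.

## 1. Introduction

Let $\Omega=\mathbb R^d$ or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. The Cucker–Smale system with weight $\phi$ and pair force $g$ is
$$\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j\ne i}\big[\phi(x_i-x_j)(v_j-v_i)+g(x_i-x_j)\big].\tag{1}$$
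For a vector field $u$ write
$$\Phi_u(x,y)=\phi(x-y)(u(y)-u(x))+g(x-y).$$
The expected limit of (1) for monokinetic data is the Euler-alignment system
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u=\mathrm{p.v.}\!\int\Phi_u(x,y)\rho(y)\,dy.\tag{2}$$
For $\phi=|z|^{-\alpha}$ with $d<\alpha<d+2$, this is the fractional Euler-alignment system of [5, 19]. For $\alpha\ge d+2$ the integral diverges for general smooth $u$. We address the problem of deriving (2) from (1).

### 1.1. Previous results

For bounded Lipschitz weights, the kinetic mean-field limit is due to Ha and Liu [11]. Carrillo and Choi [1] proved the direct limit to (2) for such weights. Kinetic limits with singular weights are known for $\alpha<1/2$ [13], for weakly singular one-dimensional or matrix-valued models [4, 16], and with an $N$-dependent cut-off [10].

For $\alpha\ge d$, the best result I know is that of Fabisiak and Peszek [6]. They obtain a weak solution of (2) as a subsequential particle limit, without a rate, when $d=1$ and $1\le\alpha<2$. They also treat $d\le2$, $\alpha=2$, assuming that the limit has no atoms. Choi, Fabisiak and Peszek [3] extend this to the couplings $|v|^{p-2}v$ with $p\ge\alpha$, which for (1) again requires $\alpha\le2$. These results do not cover the fractional system in any dimension $d\ge2$.

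Weak–strong uniqueness is known for the pressureless system with Lipschitz weights [9], and for singular weights in the presence of a pressure [20].

### 1.2. Setting

Let $0<\alpha<d+2$ and put
$$\theta=d+2-\alpha>0.$$
Let $n$ be the least integer with $n\ge2$ and $2n>\theta$. Thus $n=2$ whenever $\alpha>d-2$.

**Kernels.** We assume that $\phi\ge0$ is even, $g$ is odd, and both are $C^n$ away from $0$. For some $A\ge1$, $\kappa\ge0$ and all $0\le l\le n$, we assume
$$\begin{aligned}&\phi\ge A^{-1}|z|^{-\alpha},\quad|\nabla^l\phi|\le A|z|^{-\alpha-l},\quad|\nabla^lg|\le\kappa|z|^{1-\alpha-l}&&(0<|z|\le\tfrac14),\\&\phi+|z||\nabla\phi|\le A,\quad|\nabla g|\le\kappa&&(|z|\ge\tfrac14).\end{aligned}\tag{3}$$
This includes $\phi=|z|^{-\alpha}$ and, for $\alpha>d$, its periodization. No sign is imposed on $g$. On $\mathbb R^d$ one may take $g=\pm\nabla|z|^{-\beta}-cz$ with $0<\beta\le\alpha-2$. Newtonian attraction is allowed whenever $\alpha\ge d$.

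**Classical solutions.** A pair $(\rho,u)$ is a classical solution on $[0,T]$ if:

- $u\in C^1([0,T]\times\Omega)$, $u(t,\cdot)\in C^n$, and $L(t)=\max_{1\le l\le n}\|\nabla^lu(t)\|_\infty$ is bounded;
- $\rho_t$ is a probability density with finite first moment, transported by the flow of $u$, and
$$\|\sqrt{\rho_t}\|_\infty\le M,\qquad\operatorname{Lip}\sqrt{\rho_t}\le M;\tag{4}$$
- the second equation in (2) holds everywhere.

Condition (4) allows vacuum. It holds for densities bounded in $W^{2,\infty}$, and for Lipschitz densities bounded below.

**Weak solutions.** Let $\mu_t$ be a narrowly continuous curve of probability measures supported in a fixed compact set. Let $v$ be a Borel field with $\int|v_t|^2d\mu_t$ bounded and
$$\int_0^T\!\!\iint_{x\ne y}\big(\phi(x-y)|v(x)-v(y)|^2+|x-y|^{2-\alpha}\big)\,d\mu\,d\mu\,dt<\infty.$$
We call $(\mu,v)$ a weak solution if the following hold for all $C^1$ functions $f$, all $C^1$ fields $\xi$, and a.e. $t$:
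$$\begin{aligned}\Big[\int f\,d\mu\Big]_0^t&=\int_0^t\!\!\int(\partial_t+v\cdot\nabla)f\,d\mu,\\
\Big[\int v\cdot\xi\,d\mu\Big]_0^t&=\int_0^t\!\!\int v\cdot(\partial_t+v\cdot\nabla)\xi\,d\mu+\frac12\int_0^t\!\!\iint_{x\ne y}(\xi(x)-\xi(y))\cdot\Phi_v\,d\mu\,d\mu,\\
\Big[\int|v|^2d\mu\Big]_0^t&\le\int_0^t\!\!\iint_{x\ne y}(v(x)-v(y))\cdot\Phi_v\,d\mu\,d\mu.\end{aligned}\tag{5}$$
Every collision-free solution of (1) is a weak solution, with $\mu=N^{-1}\sum\delta_{x_i}$ and $v(x_i)=v_i$.

**The functional.** Put $r_k=2^{-k}$, and let $k_0$ be the least integer with $r_{k_0}\le(100nd)^{-1}$. Fix a smooth radial nonincreasing $\psi$ with $\psi=1$ for $|z|\le\frac12$ and $\psi=0$ for $|z|\ge1$. Fix a smooth radial probability density $\eta$ that is positive exactly on $|z|<\frac12$, and let $\eta_k=r_k^{-d}\eta(\cdot/r_k)$.

Write $\nu=\mu-\rho$ and $w=v-u$. For $\varepsilon=r_J$ with $J\ge k_0$, define
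$$K=\int|w|^2d\mu,\qquad D=\iint_{x\ne y}\phi(x-y)|w(x)-w(y)|^2d\mu\,d\mu,$$
$$F_\varepsilon=\sum_{k=k_0}^Jr_k^\theta\|\eta_k*\nu\|_{L^2}^2+\iint_{x\ne y}|x-y|^{2-\alpha}\psi\Big(\frac{2(x-y)}\varepsilon\Big)d\mu\,d\mu+\varepsilon^\theta,$$
$$H_\varepsilon=K+F_\varepsilon+W_1(\mu,\rho)^2,$$
where $W_1$ is the Wasserstein distance.

### 1.3. New results

**Theorem 1 (stability).** Let $0<\alpha<d+2$ and assume (3). Let $(\rho,u)$ be a classical solution and $(\mu,v)$ a weak solution on $[0,T]$. For every $\varepsilon=r_J$ and a.e. $t$,
$$H_\varepsilon(t)+\int_0^tD\,ds\le Ce^{Ct}H_\varepsilon(0).$$
The constant $C$ depends only on $d,\alpha,A,\kappa,M$ and $\sup L$. In particular, the two solutions coincide if their initial data do.

Let $f_t^N=N^{-1}\sum\delta_{(x_i(t),v_i(t))}$ and $f_t=\rho_t(dx)\,\delta_{u(t,x)}(dv)$.

**Theorem 2 (mean-field limit).** Let $1\le\alpha<d+2$, assume (3), and let $(\rho,u)$ be a classical solution on $[0,T]$. For distinct initial positions, (1) has a unique collision-free solution on $[0,T]$, and
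$$\sup_{t\le T}W_1(f_t^N,f_t)^2\le C_T\inf_\varepsilon H_\varepsilon(0),\tag{6}$$
with $C_T$ independent of $N$. Moreover:

**(a)** The right side tends to $0$ if $K(0)\to0$, $W_1(\mu_0^N,\rho_0)\to0$, and the initial positions satisfy
$$\lim_{r\to0}\limsup_{N\to\infty}\frac1{N^2}\sum_{0<|x_i-x_j|\le r}|x_i-x_j|^{2-\alpha}=0.$$
For $\alpha\le2$ the last condition is automatic.

**(b)** Suppose that the $x_i(0)$ are independent with law $\rho_0$, that $\rho_0$ has a finite third moment, and that $v_i(0)=u_0(x_i(0))$. Then
$$\mathbb E\sup_{t\le T}W_1(f_t^N,f_t)\le C\Big(N^{-\frac{d+2-\alpha}{2d}}+N^{-\frac1d}+N^{-\frac12}\log(1+N)\Big).$$

**Theorem 3 (uniformity in time).** Let $\Omega=\mathbb T^d$, $1\le\alpha<d+2$, $g=0$, and assume (3) with $\phi\ge A^{-1}$ everywhere. Let $(\rho,u)$ be a classical solution on $[0,\infty)$ satisfying (4) for all $t$, with $L(t)\le L_0e^{-at}$ for some $a>0$. Suppose that the initial positions are distinct and $N^{-1}\sum v_i(0)=\int\rho_0u_0$. Then there are $b,C>0$, independent of $N$ and $\varepsilon$, such that
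$$\sup_{t\ge0}\big(e^{bt}K(t)+W_1(f_t^N,f_t)^2\big)\le CH_\varepsilon(0).$$

For the periodized weight $|z|^{-\alpha}$ with $d<\alpha<d+2$ and $g=0$, the required classical solutions are known to exist.

- Let $d=1$ and $(\rho_0,u_0)\in H^{1+\alpha}\times H^3$ with $\rho_0>0$. By [19, Theorem 1.1 and §2], the solution is global, $\rho$ is uniformly bounded below and bounded in $H^{1+\alpha}$, and $u$ tends exponentially to a constant in $H^3$. **So Theorem 3 applies to all these data, for every $1<\alpha<3$.**
- In any dimension, smooth data with $\rho_0>0$ have a local smooth solution [18, §2], so Theorem 2 applies. If the oscillation of $u_0$ is small relative to the higher norms of the data, the solution is global. In that case $\rho$, $1/\rho$, $\nabla\rho$ stay bounded and $\nabla u$, $\nabla^2u$ decay exponentially [18, Theorem 1.1 and its proof]. So Theorem 3 applies.

In other settings, the existence of the classical solution is a hypothesis. I do not prove global existence of weak solutions for $\alpha>2$. For $d=\alpha=2$, Section 6 removes the a priori assumption of [6] for non-atomic data.

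### 1.4. Method and credit

The starting point is an idea of Mucha, Szlenk and Zatorska [14]. In their pressureless system, the velocity estimate does not close against a nonlocal force. They add a two-point moment $\iint F(|x-y|)\rho(x)\rho(y)$ and propagate it by the continuity equation. Young's inequality then lets each quantity control the growth of the other, whatever the sign of the force.

We apply this idea at small distances instead of large ones, through
$$2|z|^{1-\alpha}|\xi|\le|z|^{-\alpha}|\xi|^2+|z|^{2-\alpha}.$$
The moment $\iint|x-y|^{2-\alpha}$ appears in [2, 6], and $F_\varepsilon$ is a version of it relative to $\rho$. Such modulated energies are due to Duerinckx and Serfaty; see [17]. Related decompositions into scales are used in [12, 15], and a transport distance is used in [1, 7].

The main difficulty is that $D$ controls $w$ only on the particles, whose distribution may have holes and clusters at every scale. Proposition 5 overcomes this and is the main new ingredient.

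## 2. Local norms

In Sections 2 and 3 time is fixed. The measure $\mu$ is any compactly supported probability measure, $w\in L^2(\mu;\mathbb R^d)$, and $\rho$ is a probability density satisfying (4). In Sections 2–4, constants in $\lesssim$ depend only on $d,\alpha,A,M$.

Put $\|f\|_r=\max_{0\le l\le n}r^l\|\nabla^lf\|_\infty$. For $k_0\le k\le J$, let $\Gamma_k$ be the grid $r_k\mathbb Z^d$ in $\Omega$. Its points are called *nodes*, and nodes of different levels are regarded as distinct. An unrestricted sum over $p$ runs over all these levels.

For $p\in\Gamma_k$ put $r_p=r_k$. Let $Q_p(a)$ be the closed cube with centre $p$ and half-side $ar_p$, and put $Q_p=Q_p(3)$. For fixed $a$, the cubes of one level have bounded overlap. Choose smooth partitions of unity $(\chi_p)_{p\in\Gamma_k}$ with $\chi_p\ge0$, $\operatorname{supp}\chi_p\subset Q_p(1)$ and $\|\chi_p\|_{r_p}\lesssim1$. Define
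$$\nu_p=\sup\Big\{\Big|\int f\,d\nu\Big|:f\in C^n,\ \operatorname{supp}f\subset Q_p,\ \|f\|_{r_p}\le1\Big\},$$
$$\mathcal N=\sum_pr_p^{2-\alpha}\nu_p^2,\qquad P=\iint_{0<|x-y|\le\varepsilon/2}|x-y|^{2-\alpha}d\mu\,d\mu.$$

**Lemma 4.** $\mathcal N+P\lesssim F_\varepsilon$.

*Proof.* The part of $P$ with $|x-y|\le\varepsilon/4$ is bounded by the second term of $F_\varepsilon$. For $\varepsilon/4\le|z|\le\varepsilon/2$ we have $|z|^{2-\alpha}\lesssim\varepsilon^\theta(\eta_J*\eta_J)(z)$. So the rest of $P$ is bounded by a constant times
$$\varepsilon^\theta\|\eta_J*\mu\|_{L^2}^2\le2\varepsilon^\theta\|\eta_J*\nu\|_{L^2}^2+2M^2\varepsilon^\theta\lesssim F_\varepsilon.$$

Now let $p\in\Gamma_k$ and let $f$ be admissible in the definition of $\nu_p$. The operators $\Pi_j=I-(I-\eta_j*)^n$ commute, so
$$f=\Pi_kf+\sum_{j=k+1}^J\big[\Pi_j(I-\Pi_{j-1})f-\Pi_{j-1}(I-\Pi_j)f\big]+(I-\Pi_J)f.$$
We have $\|(I-\Pi_j)f\|_\infty\lesssim(r_j/r_k)^n$. Also $\Pi_j$ is $\eta_j*$ composed with $\sum_{l<n}(I-\eta_j*)^l$, which is bounded on $L^\infty$. All terms are supported in $Q_p(n+3)$.

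In each term but the last, move the factor $\eta_j*$ or $\eta_{j-1}*$ onto $\nu$. In the last, use $|\nu|\le\mu+\rho=\nu+2\rho$. With $Q'=Q_p(n+4)$ this gives
$$\nu_p\lesssim\sum_{j=k}^J\Big(\frac{r_j}{r_k}\Big)^n\|\eta_j*\nu\|_{L^1(Q')}+\Big(\frac\varepsilon{r_k}\Big)^n\|\eta_J*\rho\|_{L^1(Q')}.$$
By Cauchy–Schwarz, Minkowski's inequality and bounded overlap,
$$\Big(\sum_{p\in\Gamma_k}r_k^{2-\alpha}\nu_p^2\Big)^{1/2}\lesssim\sum_{j=k}^J\Big(\frac{r_j}{r_k}\Big)^{n-\theta/2}r_j^{\theta/2}\|\eta_j*\nu\|_{L^2}+\Big(\frac\varepsilon{r_k}\Big)^{n-\theta/2}\varepsilon^{\theta/2}.$$
Since $n>\theta/2$, Young's convolution inequality in $k$ finishes the proof. ∎

## 3. The main inequality

**Proposition 5.** For $k_0\le k\le J$, let $\Psi_k\in C^n(\Omega^2;\mathbb R^d)$ satisfy

1. $\Psi_k(x,y)=-\Psi_k(y,x)$, and $\Psi_k(x,y)=0$ for $|x-y|\ge r_k$;
2. $\|\Psi_k(\cdot,y)\|_{r_k}\le r_k^{1-\alpha}$ for all $y$;
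3. $\big\|\int\Psi_k(\cdot,y)\,dy\big\|_{r_k}\le r_k^\theta$.

Then
$$\Big|\sum_{k=k_0}^J\iint w(x)\cdot\Psi_k(x,y)\,d\nu(y)\,d\mu(x)\Big|\lesssim(D+K)^{1/2}\mathcal N^{1/2}.$$

*Proof.* For a node $p$, let $w_p$ be the $\mu$-average of $w$ on $Q_p$, or $0$ if $\mu(Q_p)=0$. Only finitely many $w_p$ are nonzero. Put
$$\mu_p=\mu(Q_p),\qquad m_p=\int_{Q_p(2)}\rho,\qquad\ell_p=\min(m_p,\mu_p),$$
$$o_p=\int_{Q_p}|w-w_p|\,d\mu,\qquad K_p=\int_{Q_p}|w|^2d\mu.$$

**Step 0: elementary bounds.** By Cauchy–Schwarz,
$$o_p^2\le\mu_p\int_{Q_p}|w-w_p|^2d\mu=\frac12\iint_{Q_p\times Q_p}|w(x)-w(y)|^2d\mu\,d\mu.$$
For $x\ne y$, the sum of $r_p^{-\alpha}$ over the cubes $Q_p$ containing both points is $\lesssim|x-y|^{-\alpha}\mathbf 1_{|x-y|\le1/4}$. Hence, using also $\theta>0$,
$$\sum_pr_p^{-\alpha}o_p^2\lesssim D,\qquad\sum_pr_p^\theta K_p\lesssim K.\tag{7}$$

Testing $\nu$ with a bump function equal to $1$ on $Q_p(2)$ gives $m_p\le\mu_p+C\nu_p$. Consequently
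$$m_p\min(\mu_p,E)\lesssim\ell_pE\qquad\text{for every }E\ge\nu_p.\tag{8}$$
Indeed, if $m_p\le2\mu_p$ then $m_p\le2\ell_p$. Otherwise $m_p\lesssim\nu_p\le E$ and $\mu_p=\ell_p$.

Finally, $\ell_p|w_p|\le m_p^{1/2}\mu_p^{1/2}|w_p|\le m_p^{1/2}K_p^{1/2}$. Thus
$$m_p\lesssim r_p^{d+2}\quad\Longrightarrow\quad r_p^{-\alpha/2}\ell_p|w_p|\lesssim r_p^{\theta/2}K_p^{1/2}.\tag{9}$$

**Step 1: localization.** For $p\in\Gamma_k$ put
$$\Psi_p(x,y)=\tfrac12(\chi_p(x)+\chi_p(y))\Psi_k(x,y),\qquad a_p(x)=\int\Psi_p(x,y)\rho(y)\,dy.$$
The kernel $\Psi_p$ is antisymmetric and supported in $Q_p(2)\times Q_p(2)$. Antisymmetry gives $\iint\Psi_p\,d\mu\,d\mu=0$ and $\int a_p\rho=0$. We may therefore define
$$s_p=\int a_p\,d\mu=\int a_p\,d\nu,$$
and we have
$$\iint w(x)\cdot\Psi_p\,d\nu(y)\,d\mu(x)=\iint(w(x)-w_p)\cdot\Psi_p\,d\nu(y)\,d\mu(x)-w_p\cdot s_p.$$
The first term on the right is $O(r_p^{1-\alpha}\nu_po_p)$. By (7), these terms sum to $O(D^{1/2}\mathcal N^{1/2})$. It remains to bound $\sum_pw_p\cdot s_p$.

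**Step 2: nodes near vacuum.** Let $B=M/r_{k_0}$, so that $B\ge8\sqrt d\,M$. Call $p$ *thick* if $\sqrt{\rho(p)}>Br_p$, and *thin* otherwise. All nodes of level $k_0$ are thin.

For any node, $\|a_p\|_{r_p}\lesssim r_p^{1-\alpha}m_p$. The two formulas for $s_p$, together with (8), give
$$|s_p|\lesssim r_p^{1-\alpha}m_p\min(\mu_p,\nu_p)\lesssim r_p^{1-\alpha}\ell_p\nu_p.$$
If $p$ is thin, (4) gives $m_p\lesssim r_p^{d+2}$. By (9) and (7),
$$\sum_{p\text{ thin}}|w_p\cdot s_p|\lesssim\sum_pr_p^{\theta/2}K_p^{1/2}\,r_p^{1-\alpha/2}\nu_p\lesssim K^{1/2}\mathcal N^{1/2}.$$

**Step 3: telescoping over thick nodes.** We use the classical hierarchical expansion in hat functions
$$\Lambda_p(x)=\prod_{i=1}^d\big(1-|x^i-p^i|/r_p\big)_+.$$
Put $U_k=\sum_{p\in\Gamma_k\text{ thick}}w_p\Lambda_p$, so that $U_{k_0}=0$. For $k>k_0$, the function $U_k-U_{k-1}$ is continuous and multi-affine on each cell of $\Gamma_k$. Hence
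$$U_k-U_{k-1}=\sum_{p\in\Gamma_k}c_p\Lambda_p,\qquad c_p=U_k(p)-U_{k-1}(p).$$

Call $p'\in\Gamma_{k-1}$ a *parent* of $p\in\Gamma_k$ if $\Lambda_{p'}(p)>0$. Then $|p-p'|_\infty\le r_k$, so $Q_p\subset Q_{p'}$ and $Q_p(2)\subset Q_{p'}(2)$. If a parent is thick, then $\sqrt{\rho(p)}>2Br_k-\sqrt d\,Mr_k\ge Br_k$, so $p$ is thick. It follows that $c_p=0$ for thin $p$. For thick $p$,
$$c_p=\sum_{p'\text{ parent}}\Lambda_{p'}(p)\big(w_p-w_{p'}\mathbf 1_{p'\text{ thick}}\big).$$
For a thick parent, use $\mu_p|w_p-w_{p'}|\le o_{p'}$. For a thin parent, use $m_p\le m_{p'}\lesssim r_p^{d+2}$ and (9). Each node has at most $2^d$ parents and is a parent of at most $3^d$ nodes. So (7) yields
$$\sum_{p\text{ thick}}r_p^{-\alpha}\ell_p^2|c_p|^2\lesssim D+K.\tag{10}$$

Writing $U_j=\sum_{k_0<k\le j}(U_k-U_{k-1})$, we obtain
$$\sum_{q\text{ thick}}w_q\cdot s_q=\sum_j\sum_{q\in\Gamma_j}U_j(q)\cdot s_q=\sum_{p\text{ thick}}c_p\cdot S_p,\tag{11}$$
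where, for $p\in\Gamma_k$,
$$S_p=\sum_{j=k}^J\int h_{p,j}\,d\mu=\sum_{j=k}^J\int h_{p,j}\,d\nu,\qquad h_{p,j}=\sum_{q\in\Gamma_j}\Lambda_p(q)a_q.$$

**Step 4: cancellation.** Fix a thick $p\in\Gamma_k$ and $j\ge k$, and write $r=r_k$. The function $h_{p,j}$ is supported in $Q_p$. We claim that
$$\|h_{p,j}\|_{r_j}\lesssim(r_j/r)^\theta\,r^{1-\alpha}m_p.\tag{12}$$

On $Q_p(4)$ we have $|\sqrt\rho-\sqrt{\rho(p)}|\le\frac12\sqrt{\rho(p)}$. On this cube, therefore, $\rho$ is comparable to $\rho(p)$ and to $m_pr^{-d}$, and $|\nabla\rho|\le2M\sqrt\rho\lesssim\rho(p)/r$.

Let $\lambda=\sum_{q\in\Gamma_j}\Lambda_p(q)\chi_q$, so that $0\le\lambda\le1$. For $1\le l\le n$,
$$\nabla^l\lambda(x)=\sum_{q\in\Gamma_j}(\Lambda_p(q)-\Lambda_p(x))\nabla^l\chi_q(x),$$
and hence $r_j^l|\nabla^l\lambda|\lesssim r_j/r$.

Fix $x_0\in Q_p$ and put $\gamma=\lambda(x_0)\rho(x_0)$. Then
$$h_{p,j}(x)=\gamma\int\Psi_j(x,y)\,dy+\int\Psi_j(x,y)\Big[\frac{\lambda(x)+\lambda(y)}2\rho(y)-\gamma\Big]dy.$$
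Differentiate at $x=x_0$. Only points with $|y-x_0|\le r_j$ contribute, and they lie in $Q_p(4)$. There the bracket and its scaled derivatives $r_j^l\nabla_x^l$ are $O(\rho(p)r_j/r)$. Hypotheses 2 and 3 give, for $0\le l\le n$,
$$r_j^l|\nabla^lh_{p,j}(x_0)|\lesssim\rho(p)r_j^\theta+r_j^{d+1-\alpha}\rho(p)\frac{r_j}r\lesssim r_j^\theta\,\frac{m_p}{r^{d+1}}.$$
This proves (12).

**Step 5: summation.** For $p\in\Gamma_k$ put
$$E_p=\sum_{j=k}^J(r_j/r_k)^\theta\sum_{q\in\Gamma_j\cap Q_p(4)}\nu_q\ \ge\ \nu_p.$$
Apply (12) to both formulas for $S_p$. In the second, first split $h_{p,j}=\sum_{q\in\Gamma_j}\chi_qh_{p,j}$. Using (8), we get for thick $p$
$$|S_p|\lesssim r_p^{1-\alpha}m_p\min(\mu_p,E_p)\lesssim r_p^{1-\alpha}\ell_pE_p.\tag{13}$$

The inner sum in $E_p$ has $O((r_k/r_j)^d)$ terms. Since $\theta-\frac d2+\frac\alpha2-1=\frac\theta2$, Cauchy–Schwarz gives
$$r_k^{1-\alpha/2}E_p\lesssim\sum_{j=k}^J(r_j/r_k)^{\theta/2}\Big(\sum_{q\in\Gamma_j\cap Q_p(4)}r_j^{2-\alpha}\nu_q^2\Big)^{1/2}.$$
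Square this, apply Cauchy–Schwarz in $j$, and use bounded overlap:
$$\sum_pr_p^{2-\alpha}E_p^2\lesssim\sum_{k\le j}(r_j/r_k)^{\theta/2}\sum_{q\in\Gamma_j}r_j^{2-\alpha}\nu_q^2\lesssim\mathcal N.$$
With (10) and (13), this bounds (11) by $C(D+K)^{1/2}\mathcal N^{1/2}$. ∎

## 4. Proof of Theorem 1

We may assume $H_\varepsilon(0)<\infty$. By the definition of a weak solution, $K$, $D$ and $F_\varepsilon$ are integrable in time.

### 4.1. The transport distance

Let $f$ be smooth and $1$-Lipschitz. Solve $(\partial_s+u\cdot\nabla)\zeta=0$ backward from $\zeta(t)=f$. Then $\operatorname{Lip}\zeta(s)\le\exp\int_s^tL$, and
$$\int f\,d\nu_t=\int\zeta(0)\,d\nu_0+\int_0^t\!\!\int\nabla\zeta\cdot w\,d\mu\,ds.$$
By Kantorovich duality, $W_1(\mu_t,\rho_t)\le Z(t)$, where
$$Z'=LZ+K^{1/2},\qquad Z(0)=W_1(\mu_0,\rho_0).$$
Put $V=F_\varepsilon+Z^2$.

### 4.2. The kinetic energy

Use (5) with $f=|u|^2$ and $\xi=u$, and note that $\Phi_v=\Phi_u-\phi(x-y)(w(x)-w(y))$. With the equation for $u$, this gives
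$$K(t)+\int_0^tD\le K(0)+2\int_0^t\Big(\mathcal I-\int w\cdot(w\cdot\nabla)u\,d\mu\Big),$$
where
$$\mathcal I=\frac12\iint_{x\ne y}(w(x)-w(y))\cdot\Phi_u\,d\mu\,d\mu-\int w(x)\cdot\Big(\mathrm{p.v.}\!\int\Phi_u(x,y)\rho(y)\,dy\Big)d\mu(x).$$
Split $\Phi_u$ according to the following partition in $z=x-y$:
$$1=\big(1-\psi(z/r_{k_0})\big)+\sum_{k=k_0}^J\psi_k(z)+\psi(2z/\varepsilon),\qquad\psi_k(z)=\psi(z/r_k)-\psi(2z/r_k).$$
By antisymmetry, each piece $\Psi$ other than the last contributes $\iint w(x)\cdot\Psi\,d\nu(y)\,d\mu(x)$ to $\mathcal I$. We will use the identity
$$\Phi_u(x,x+z)+\Phi_u(x,x-z)=\phi(z)\big(u(x+z)+u(x-z)-2u(x)\big).\tag{14}$$

*The far piece.* By (3), it is Lipschitz in $y$ with constant $\lesssim L+\kappa$. It contributes $O((L+\kappa)K^{1/2}Z)$.

*The intermediate pieces.* Let $\Psi_k=\psi_k\Phi_u$, which is supported in $r_k/4\le|x-y|\le r_k$. By (3), it satisfies hypothesis 1 of Proposition 5, and hypothesis 2 up to a factor $C(L+\kappa)$.

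For $|z|\le r_k$, the second difference in (14) is $O(Lr_k^2)$. Its first $x$-derivatives are $O(Lr_k)$, and those of orders $2,\dots,n$ are $O(L)$. Hence
$$\Big\|\int\Psi_k(\cdot,y)\,dy\Big\|_{r_k}\lesssim Lr_k^{d-\alpha+2}=Lr_k^\theta.$$
By Proposition 5 and Lemma 4, these pieces together contribute $O((L+\kappa)(D+K)^{1/2}F_\varepsilon^{1/2})$.

*The near piece.* Here $|\Phi_u|\lesssim(L+\kappa)|x-y|^{1-\alpha}$. By Cauchy–Schwarz, the $\mu\otimes\mu$ term is $O((L+\kappa)D^{1/2}P^{1/2})$. Since $\rho$ is bounded and Lipschitz, (14) bounds the principal value by
$$C(L+\kappa)\int_{|z|\le\varepsilon}|z|^{2-\alpha}dz\lesssim(L+\kappa)\varepsilon^\theta\le(L+\kappa)F_\varepsilon^{1/2}.$$

Collecting these bounds and using Lemma 4, we have for a.e. $t$
$$K(t)+\int_0^tD\le K(0)+C\int_0^t\Big(LK+(L+\kappa)(D+K)^{1/2}V^{1/2}\Big).\tag{15}$$

### 4.3. The two-point functional

Put $G_k=r_k^\theta\,\eta_k*\eta_k$. It is even, vanishes for $|z|\ge r_k$, and satisfies $|\nabla^lG_k|\lesssim r_k^{2-\alpha-l}$. Since $\partial_t\nu+\operatorname{div}(u\nu+w\mu)=0$,
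$$\begin{aligned}\frac d{dt}\,r_k^\theta\|\eta_k*\nu\|_{L^2}^2={}&\iint(u(x)-u(y))\cdot\nabla G_k(x-y)\,d\nu\,d\nu\\&+2\iint w(x)\cdot\nabla G_k(x-y)\,d\nu(y)\,d\mu(x).\end{aligned}$$

Insert $\sum_{p\in\Gamma_k}\chi_p(x)=1$ in the first integral. The $p$-th kernel is supported in $Q_p\times Q_p$. Its derivatives $\nabla_x^l\nabla_y^{l'}$, for $l,l'\le n$, are $O(Lr_k^{2-\alpha-l-l'})$. Only $n$ derivatives of $u$ occur, because the mixed derivatives of $u(x)-u(y)$ vanish. Applying the definition of $\nu_p$ in $y$ and then in $x$ bounds this piece by $CLr_k^{2-\alpha}\nu_p^2$. So the first integrals sum to $O(L\mathcal N)$.

The kernels $\nabla G_k(x-y)$ have zero integral in $y$ and satisfy the hypotheses of Proposition 5 up to a constant. So the second integrals sum to $O((D+K)^{1/2}\mathcal N^{1/2})$.

For the second term of $F_\varepsilon$, consider the smooth functions
$$\beta_\tau(z)=|z|^{2-\alpha}\psi(2z/\varepsilon)\big(1-\psi(z/\tau)\big).$$
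They satisfy $|\nabla\beta_\tau|\lesssim|z|^{1-\alpha}\mathbf 1_{0<|z|\le\varepsilon/2}$ uniformly in $\tau$. The continuity equation, applied in both variables, gives
$$\frac d{dt}\iint\beta_\tau(x-y)\,d\mu\,d\mu=\iint\nabla\beta_\tau(x-y)\cdot(v(x)-v(y))\,d\mu\,d\mu\lesssim LP+D^{1/2}P^{1/2}.$$
Integrate in time and let $\tau\downarrow0$, using monotone convergence. With Lemma 4 and the equation for $Z$, we conclude that
$$V(t)\le V(0)+C\int_0^t\Big(LV+(D+K)^{1/2}V^{1/2}\Big).\tag{16}$$

### 4.4. Conclusion

Add (15) and (16) and apply Young's inequality:
$$(K+V)(t)+\frac12\int_0^tD\le H_\varepsilon(0)+C\int_0^t(K+V).$$
Gronwall's lemma proves the estimate.

If the initial data coincide, then $H_\varepsilon(0)\lesssim\varepsilon^\theta$, because $\rho_0$ is bounded. Letting $\varepsilon\to0$ gives $\mu_t=\rho_t$ and $v=u$ $\mu_t$-almost everywhere, for a.e. $t$. ∎

For a particle solution, the same argument gives (15) and (16) between any two times, and hence in differential form.

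## 5. The particle system

### 5.1. Absence of collisions

For $\phi=|z|^{-\alpha}$ and $g=0$ on $\mathbb R^d$, this is proved in [2]. We adapt that cluster argument to (3). In this subsection only, constants may depend on $N$ and on the solution.

Suppose that the maximal collision-free solution ends at $t_*\le T$. Theorem 1 bounds $K$, $W_1(\mu,\rho)$ and $\int_0^tD$ on $[0,t_*)$. So positions and velocities are bounded, and the positions converge as $t\uparrow t_*$. Some of the limits must coincide, since otherwise the solution extends.

If $\alpha\ge2$, a colliding pair satisfies
$$\Big|\frac d{dt}\log|x_i-x_j|\Big|\le L+\frac{|w(x_i)-w(x_j)|}{|x_i-x_j|}\le L+CD^{1/2}$$
near $t_*$. The right side is integrable, which is a contradiction.

Let $1\le\alpha<2$. Take a maximal set $\mathcal C$ of at least two particles with the same limit, and put
$$X^2=\sum_{i,j\in\mathcal C}|x_i-x_j|^2,\qquad U^2=\sum_{i,j\in\mathcal C}|v_i-v_j|^2.$$
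Then $X\to0$ and $|X'|\le U\le C$. Near $t_*$ the forces from outside $\mathcal C$ are bounded. Inside $\mathcal C$ we have $\phi\ge cX^{-\alpha}$ and $|g|^2/\phi\le CX^{2-\alpha}$. Symmetrization and Young's inequality give
$$(U^2)'\le-cX^{-\alpha}U^2+CX^{2-\alpha}+CU.$$
For $R$ large, the second term is absorbed by the first on the set $\{U>RX\}$. As $\alpha\ge1$ and $X\le1$, it follows that a.e. near $t_*$
$$\frac d{dt}(U-RX)_+\le-c'\,\frac UX\,\mathbf 1_{U>RX}+C.$$
So $U/X$ is integrable up to $t_*$. Since $|(\log X)'|\le U/X$, this contradicts $X\to0$.

### 5.2. Proof of Theorem 2

Comparing both measures with the image of $\mu_t$ under $x\mapsto(x,u(t,x))$ gives
$$W_1(f_t^N,f_t)\le K^{1/2}+(1+L)W_1(\mu_t,\rho_t).\tag{17}$$
So (6) follows from Theorem 1 and Section 5.1.

**(a)** We have $\|\eta_k*\nu_0\|_{L^2}\le\|\nabla\eta_k\|_{L^2}W_1(\mu_0^N,\rho_0)$. Let $N\to\infty$ with $\varepsilon$ fixed, and then let $\varepsilon\to0$. For $\alpha\le2$ and $r\le1$, the $\limsup$ in the hypothesis is at most $(\rho_0\otimes\rho_0)\{|x-y|\le r\}$, which tends to $0$.

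**(b)** Choose $\varepsilon$ comparable to $N^{-1/d}$. By independence, $\mathbb E\|\eta_k*\nu_0\|_{L^2}^2\le CN^{-1}r_k^{-d}$. The second term of $F_\varepsilon(0)$ has expectation $O(\varepsilon^\theta)$. Hence
$$\mathbb EF_\varepsilon(0)\le\frac CN\sum_{k=k_0}^Jr_k^{2-\alpha}+C\varepsilon^\theta\le C\Big(N^{-\theta/d}+\frac{\log(1+N)}N\Big).$$
For a law with a finite third moment, [8, Theorem 1] gives
$$\mathbb EW_1(\mu_0^N,\rho_0)\le C\big(N^{-1/d}+N^{-1/2}\log(1+N)\big).$$
Since $K(0)=0$, taking square roots and then expectations in (6) proves (b). ∎

### 5.3. Proof of Theorem 3

Both systems conserve momentum, by antisymmetry. So $|\int w\,d\mu|=|\int u\,d\nu|\le LZ$. Since $\phi\ge A^{-1}$,
$$K=\Big|\int w\,d\mu\Big|^2+\frac12\iint|w(x)-w(y)|^2d\mu\,d\mu\le L^2V+\frac A2D.$$
Insert this in the differential form of (15), with $\kappa=0$, and apply Young's inequality. For some $c>0$,
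$$K'+2c(D+K)\le CL^2(K+V).$$
The differential form of (16) gives, for any $b>0$,
$$V'\le CLV+ce^{bt}(D+K)+Ce^{-bt}V.$$
Take $b=\min(a,c)$ and $Y=e^{bt}K+V$. Then
$$Y'\le C\big(e^{bt}L^2+L+e^{-bt}\big)Y\le Ce^{-bt}Y.$$
Hence $\sup_tY\le CY(0)=CH_\varepsilon(0)$, and (17) finishes the proof. ∎

## 6. The critical planar case

The two-point argument also removes the a priori assumption in [6].

**Proposition 6.** Let $\Omega=\mathbb R^d$, $\phi=|z|^{-2}$ and $g=0$. Consider collision-free solutions of (1) with $N^{-1}\sum|v_i(0)|^2\le E$, such that $\mu_0^N$ converges narrowly to a non-atomic measure $\rho_0$. Then for every $t$, every narrow limit point of $\mu_t^N$ is non-atomic.

*Proof.* By Cauchy–Schwarz and the energy identity,
$$\frac1{N^2}\sum_{i\ne j}\log^2\frac{|x_i(t)-x_j(t)|}{|x_i(0)-x_j(0)|}\le\frac t{N^2}\sum_{i\ne j}\int_0^t\frac{|v_i-v_j|^2}{|x_i-x_j|^2}\,ds\le tE.$$
So for $0<r<R$,
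$$(\mu_t^N\otimes\mu_t^N)\{|x-y|<r\}\le(\mu_0^N\otimes\mu_0^N)\{|x-y|\le R\}+\frac{tE}{\log^2(R/r)}.$$
Let $N\to\infty$, then $r\to0$, then $R\to0$. The product of the limit measure with itself gives no mass to the diagonal. ∎

Let $d=\alpha=2$, let $\rho_0$ be a compactly supported probability measure, and let $u_0\in L^\infty(\rho_0)$. Part (B) of the mean-field theorem in [6] constructs a limit of such particle solutions on any interval $[0,T]$. It shows that the limit is a weak solution of the Euler-alignment system, in the sense of [6], provided its density is non-atomic for a.e. time. By Proposition 6, this proviso holds whenever $\rho_0$ is non-atomic.
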